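\documentclass[a4paper,12pt]{amsproc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newcommand\Z{{\mathbb Z}}
\newcommand\Q{{\mathbb Q}}
\newcommand\C{{\mathbb C}}
\newcommand\F{{\mathbb F}}
\newcommand\PP{{\mathbb P}}
\newcommand\A{{\mathbb A}}
\newcommand\cL{{\mathcal L}}
\newcommand\Gal{{\mathrm{Gal}}}
\newcommand\Hom{{\mathrm{Hom}}}
\newcommand\Tr{{\mathrm{Tr}}}
\newcommand\ord{{\mathrm{ord}}}
\newcommand\rank{{\mathrm{rank}\,}}
\newcommand\Sel{{\mathrm{Sel}}}
\newcommand\ur{{\mathrm{ur}}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\renewcommand\le{\leqslant}
\renewcommand\ge{\geqslant}

\begin{document}

\title[Elliptic curves of prescribed rank]{Cyclotomic classes and elliptic curves of prescribed rank over global function fields}
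\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{11G05, 11G40, 11R58, 11T22}

\begin{abstract}
Tate and Shafarevich~(1967) and Ulmer~(2002) showed that the ranks of elliptic curves over a global function field are unbounded. Zywina~(2026) showed that each of the ranks $0,1,2,3,4$ occurs infinitely often over every number field. In this paper, we determine which integers occur as ranks over an arbitrary global function field $K$ of odd characteristic: every nonnegative integer is the rank of infinitely many non-isotrivial elliptic curves over $K$. We split the $L$-function along the cyclotomic classes of an auxiliary finite field. Each class carries a central zero, for the same reason that semi-primitive Gauss sums are pure, and all other central zeros are removed by a quadratic twist.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}
Let $p$ be a prime, $q$ a power of $p$, and $k=\F_q$. Let $K$ be a global function field with constant field $k$. For an elliptic curve $E$ over $K$, the group $E(K)$ is finitely generated. We call $E$ {\it non-isotrivial} if $j(E)\notin k$. We are concerned with the following question, which can be asked for any global field:
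\begin{center}
{\it Which integers occur as the rank of $E(K)$?}
\end{center}

Over number fields, it is not known whether the ranks are bounded, and exact ranks are known to occur in general only when they are small. Mazur and Rubin~\cite{MR} treated rank $0$ by controlling the $2$-Selmer groups of quadratic twists. Koymans and Pagano~\cite{KP} treated rank $1$. Zywina~\cite{Zy} proved that each $r\le 4$ is the rank of infinitely many elliptic curves over every number field. See \cite{Sa} for ranks $4$ and $6$ over $\Q(i)$, and \cite{Po} for heuristics.

Over function fields, the ranks are unbounded. Tate and Shafarevich~\cite{TS} showed this with isotrivial curves, and Ulmer gave non-isotrivial examples.
\begin{theorem}{\em (\cite{U02})}
The curve $y^2+xy=x^3-t^{p^n+1}$ has rank at least $(p^n-1)/2n$ over $\F_p(t)$.
\end{theorem}
Both results come from Gauss and Jacobi sums which are {\it pure}, that is, equal to a root of unity times a power of $\sqrt p$. Ulmer~\cite{U07} later explained the resulting central zeros by a parity argument for Kummer extensions, and Pries and Ulmer~\cite{PU} did the same for Artin--Schreier extensions. For certain explicit families over $k(t)$ the rank is known exactly; see \cite{CHU,PU,U02}. After base change to a general $K$, these formulas give only lower bounds. We know of no earlier result which answers the question above for any global field. Our main theorem answers it for all global function fields of odd characteristic.

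\begin{theorem}\label{thm:main}
Let $K$ be a global function field of odd characteristic and let $r\ge 0$ be an integer. Then there are infinitely many non-isotrivial elliptic curves $E$ over $K$, with distinct $j$-invariants, such that
\[
\rank E(K)=\ord_{s=1}L(E/K,s)=r.
\]
In particular, their Tate--Shafarevich groups are finite.
\end{theorem}

The plan of the proof resembles Momihara's construction of skew Hadamard difference sets \cite[Section~4]{Mo}. There, a character sum over a union of cyclotomic classes is expanded into Gauss sums. The pure ones are kept, and the index set is chosen to annihilate all the others. We use no theorem of \cite{Mo}, but we treat an $L$-function in the same way. It is split into factors, one for each cyclotomic class of a suitable finite field and two more. The factor of each class has a pure reciprocal root at the central point, and the number of classes can be any integer prime to $p$. We then choose a quadratic twist so that no unwanted reciprocal root lies at the central point.

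The proof has three parts. First, in Section~\ref{sec:tower}, we build a tower $k(t)\subseteq k(u)\subset K$ which forces $r$ central zeros. The parity argument used there is due to Ulmer \cite{U07,PU}. Second, in Subsection~\ref{subsec:crit}, we show that the vanishing of certain modified $2$-Selmer groups bounds the {\it analytic} rank. This is in the spirit of Shioda's height formula~\cite{Sh} and of Jochnowitz congruences~\cite{BD}. Third, in Subsection~\ref{subsec:twist}, we make all these groups vanish at once by the twisting method of Mazur and Rubin \cite{MR,KMR}. The rational points are then supplied by the Gross--Zagier--Zhang formula of Qiu~\cite{Qiu}.

\section{Preliminaries}
From now on $p$ is odd, $k_m$ is the extension of $k$ of degree $m$, and $F=k(t)$. For a place $x$, we write $F_x$ for the completion and $I_x$ for an inertia group. A quadratic character $\chi$ of the absolute Galois group $G_F$ is {\it trivial at} $x$ if it is trivial on $G_{F_x}$. By weak approximation, we may prescribe $\chi$ at any finite set of places. The twist of $E$ by $\chi$ is denoted by $E^\chi$, and we identify $E^\chi[2]$ with $E[2]$.

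\subsection{Basic properties of $L$-functions}
Let $K/F$ be a finite separable extension, and let $X$ be the set of $F$-embeddings of $K$ into a separable closure of $F$. Let $(\ ,\ )$ be the form on $\Z_2[X]$ for which $X$ is orthonormal. By a {\it factor} we mean a $G_F$-stable orthogonal direct summand $W$ of $\Z_2[X]$. For a non-isotrivial elliptic curve $E$ over $F$, put
\[
T_W=T_2E\otimes W,\qquad N_W=T_W/2T_W=E[2]\otimes W/2W.
\]
The Weil pairing and $(\ ,\ )$ give a perfect alternating pairing $T_W\times T_W\to\Z_2(1)$.

Let $U\subset\PP^1_k$ be a nonempty affine open set over which $E$ has good reduction and $K/F$ is unramified, and let $\overline U=U\times\overline k$. Define
\[
H_W=\ker\Big(H^1(\overline U,T_W\otimes\Q_2)\to\bigoplus_{x\notin\overline U}H^1(I_x,T_W\otimes\Q_2)\Big).
\]
This is also the image of $H^1_c(\overline U,T_W\otimes\Q_2)$. Let $\phi$ be the geometric Frobenius. We use the following standard facts; see \cite{U11}.
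\begin{itemize}
\item[(i)] $H^0(\overline U,T_W)=0$, and the cup product gives a nondegenerate symmetric $\phi$-invariant pairing $\langle\ ,\ \rangle\colon H_W\times H_W\to\Q_2$.
\item[(ii)] $L(E,W,s)=\det(1-q^{1-s}\phi\mid H_W)$. Thus its order $R_W$ at $s=1$ is the dimension of the generalized eigenspace of $\phi$ for the eigenvalue $1$.
\item[(iii)] If $\Z_2[X]$ is the orthogonal sum of the factors $W$, then $L(E/K,s)=\prod_W L(E,W,s)$.
\item[(iv)] $\rank E(K)\le\ord_{s=1}L(E/K,s)$, and equality implies that the Tate--Shafarevich group is finite \cite{Ta,KT}.
\item[(v)] The root number $w(E/K)=(-1)^{\ord_{s=1}L(E/K,s)}$ is a product of local root numbers~\cite{De}. The local root number is $-1$ for split and $+1$ for nonsplit multiplicative reduction. It is $\chi(-1)$ for the twist of a curve with good reduction by a local quadratic character $\chi$ \cite{Ro}.
\end{itemize}

\begin{lemma}\label{lem:parity}
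$R_W\equiv\dim H_W^{\phi=1}\pmod 2$.
\end{lemma}
\begin{proof}
The generalized eigenspace is nondegenerate. On it, $\log\phi$ is skew-adjoint and hence has even rank, and its kernel is $H_W^{\phi=1}$.
\end{proof}

For a place $x$ of $F$, let $n_x$ be the sum of the relative residue degrees of the places of $K$ above $x$. This is the number of points in a geometric fibre above $x$.

\begin{lemma}\label{lem:sign}
Let $\Sigma$ be a set of places where $E$ has multiplicative reduction. Suppose that $\chi$ is unramified and nontrivial at the places of $\Sigma$, and trivial at all other bad places of $E$. Then
\[
w(E^\chi/F)=(-1)^{|\Sigma|}w(E/F),\qquad w(E^\chi/K)=w(E/K)\prod_{x\in\Sigma}(-1)^{n_x}.
\]
Moreover, the conductor exponents of $E$ and $E^\chi$ have the same parity at every place.
\end{lemma}
\begin{proof}
The product of the values $\chi_{x'}(-1)$ over all places $x'$ of $K$ is $1$, and the places above the bad places of $E$ contribute $1$. By (v), the places above the good places of $E$ therefore contribute $1$ to $w(E^\chi/K)$. Above $x\in\Sigma$, split and nonsplit reduction are interchanged exactly at the places of odd relative residue degree, and their number is congruent to $n_x$ modulo $2$. This gives the second formula, and the first is the case $K=F$. Finally, the conductor exponent can change only at a good place of $E$, and only from $0$ to $2$.
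\end{proof}

The next lemma is a cohomological form of the local correction terms in the height pairing~\cite{Sh}. Suppose that $\xi_x\in H^1(I_x,T_W)$ is torsion. It is then represented by a cocycle $\tau\mapsto\tau s_x-s_x$ with $s_x\in T_W\otimes\Q_2$, and the image $\overline s_x$ of $s_x$ in $T_W\otimes\Q_2/\Z_2$ is fixed by $I_x$. Put
\[
\lambda_x(\xi_x)=\overline s_x\cup\xi_x\in H^1(I_x,\Q_2/\Z_2(1))=\Q_2/\Z_2.
\]
This does not depend on $s_x$, because invariants of $T_W\otimes\Q_2$ pair trivially with torsion classes. It is killed by every integer which kills $\xi_x$.

\begin{lemma}\label{lem:link}
Let $\xi\in H^1(\overline U,T_W)$ have torsion restriction $\xi_x$ to $I_x$ for every $x\notin\overline U$. Then $\langle\xi,\xi\rangle\equiv\pm\sum_x\lambda_x(\xi_x)\pmod{\Z_2}$.
\end{lemma}
\begin{proof}
Represent $\xi$ by a $T_W$-valued cocycle, and choose $s_x$ trivializing this cocycle on $I_x$. These data define a lift $\xi_c\in H^1_c(\overline U,T_W\otimes\Q_2)$ of $\xi$, and $\langle\xi,\xi\rangle$ is the trace of $\xi_c\cup\xi$. Modulo $T_W$ the cocycle vanishes. So the image of $\xi_c$ in $H^1_c(\overline U,T_W\otimes\Q_2/\Z_2)$ is, up to sign, the boundary of $(\overline s_x)_x$. Its cup product with $\xi$ is the boundary of $(\overline s_x\cup\xi_x)_x$, whose trace is the sum of these terms.
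\end{proof}

\subsection{Selmer groups}\label{subsec:selmer}
Let $\cL_x=\cL_x(E,W)$ be the image of
\[
H^1(F_x,T_W)/2\hookrightarrow H^1(F_x,N_W).
\]
By Shapiro's lemma, $H^1(F_x,T_W)$ is a direct summand of $\bigoplus_{x'|x}H^1(K_{x'},T_2E)$. Since $p\ne 2$, each of the latter groups is the $2$-adic completion of $E(K_{x'})$, which is finite. Thus $H^1(F_x,T_W)$ is finite, and $\cL_x$ is the $W$-component of the usual Kummer image. By local duality~\cite[Chapter~I]{Mi}, $\cL_x$ is its own orthogonal complement under the Tate pairing, and
\begin{equation}\label{eq:locdim}
\dim H^1(F_x,N_W)=2\dim\cL_x=2\dim H^0(F_x,N_W).
\end{equation}

\begin{lemma}\label{lem:transverse}
Suppose that $E$ has good reduction at $x$ and that $K/F$ is unramified at $x$. Then $\cL_x(E,W)$ is the unramified subgroup $H^1_\ur(F_x,N_W)$. If $\chi$ is ramified at $x$, then $\cL_x(E^\chi,W)\cap H^1_\ur(F_x,N_W)=0$.
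\end{lemma}
\begin{proof}
The first assertion is well known. For the second, put $T=T_W\otimes\chi$. A generator of tame inertia acts on $T$ by $-1$. Hence $H^1(F_x,T)$ injects into $H^1(I_x,T)=T/2T$, and the latter maps isomorphically to $H^1(I_x,N_W)$.
\end{proof}

Now choose subspaces $\cL'_x\subseteq\cL_x$, with equality for almost all $x$, and put $\kappa_W=\sum_x\dim(\cL_x/\cL'_x)$. Let
\[
\Sel'_W\subseteq\Sel_W\subseteq\Sel''_W\subseteq H^1(F,N_W)
\]
be the finite groups defined by the local conditions $\cL'_x$, $\cL_x$ and $(\cL'_x)^\perp$, respectively. Since $N_W$ is self-dual, the Greenberg--Wiles formula \cite[Theorem~8.7.9]{NSW} and \eqref{eq:locdim} give
\begin{equation}\label{eq:GW}
\dim\Sel''_W=\dim\Sel'_W+\kappa_W.
\end{equation}

\begin{lemma}\label{lem:rank}
Assume that $H^0(F,N_W)=0$. Then $\Lambda_W=H^1(U,T_W)$ is a lattice in $H_W^{\phi=1}$, and $\Lambda_W/2\Lambda_W$ injects into $\Sel_W$. In particular, if $\Sel'_W=0$, then $\dim H_W^{\phi=1}\le\kappa_W$.
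\end{lemma}
\begin{proof}
The assumption implies that $\Lambda_W$ is torsion-free. By (i) and the Hochschild--Serre sequence, $\Lambda_W=H^1(\overline U,T_W)^{\phi=1}$. Its elements restrict to torsion classes on each $I_x$, since $H^1(F_x,T_W)$ is finite. Hence $\Lambda_W\otimes\Q_2=H_W^{\phi=1}$. The group $\Lambda_W/2\Lambda_W$ injects into $H^1(F,N_W)$, and it lands in $\Sel_W$ by the definition of $\cL_x$. Finally, $\dim(\Sel_W/\Sel'_W)\le\kappa_W$.
\end{proof}

\subsection{Simple central zeros}
We will need the following consequences of the Gross--Zagier--Zhang formula over function fields.

\begin{theorem}\label{thm:qiu}{\em (\cite{Qiu})}
Let $E$ be an elliptic curve over a global function field $F'$.
\begin{itemize}
\item[(1)] If $L(E/F',s)$ has a simple zero at $s=1$, then $E(F')$ has rank $1$.
\item[(2)] Let $F''/F'$ be a separable quadratic extension, and let $\psi$ be a Hecke character of $F''$ of finite order which is trivial on the ideles of $F'$. Suppose that $E$ has split multiplicative reduction at a place of $F'$ which is inert in $F''$ and above which $\psi$ is unramified. If $L(E/F'',\psi,s)$ has a simple zero at $s=1$, then $\psi$ or $\psi^{-1}$ occurs in $E((F'')^{\mathrm{ab}})\otimes\C$.
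\end{itemize}
\end{theorem}
Part (2) follows from the formula in the usual way. The sign of the functional equation is $-1$, so the local root numbers single out an incoherent quaternion algebra, which is ramified at the given place. The curve $E$ is a quotient of the Jacobian of the associated modular curve. For a suitable test vector, the height of the corresponding Heegner point is a nonzero multiple of $L'(E/F'',\psi,1)$.

\section{Central zeros from cyclotomic classes}\label{sec:tower}
Fix $K$ and $r$ as in Theorem~\ref{thm:main}. Write
\[
r=e+\epsilon,\qquad\epsilon\in\{0,1\},\qquad e=0\ \mbox{ or }\ p\nmid e.
\]

\subsection{A tower of function fields}
We begin with a map to the projective line. The device of adding a $p$-th power is borrowed from Poonen~\cite{PoB}.

\begin{lemma}\label{lem:u}
There are $u\in K$ and $b\in\overline k$ such that $K/k(u)$ is separable of odd prime degree $d$, and the geometric fibre of $u$ over $b$ has exactly $d-1$ points.
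\end{lemma}
\begin{proof}
Let $P$ be a place of $K$ with uniformizer $z$, and let $R_0$ be a place of large degree prime to $p$. By Riemann--Roch, there is $u_0\equiv z^2\pmod{P^3}$ with polar divisor $R_0$. The differential $du_0$ has a simple zero at $P$. Let $Q_1,\ldots,Q_l$ be its other zeros, and let $b\ne0$ generate the residue field of $P$ over $k$.

For every place $R$ of large degree, there is a function $h$ with polar divisor $R$ such that $h(P)^p=b$ and $h(Q_i)^p=-u_0(Q_i)$ for all $i$. Put $u=u_0+h^p$. Its degree is $d=\deg R_0+p\deg R$. Places of all large degrees exist, so we can make $d$ an odd prime by Dirichlet's theorem.

Since $du=du_0$, the ramified points other than poles lie over $P$ and the $Q_i$. Those over the $Q_i$ map to $0$. Those over $P$ have ramification index $2$ and map bijectively to the conjugates of $b$.
\end{proof}

The Galois group of the normal closure of $K/k(u)$ is transitive of prime degree and contains a transposition, so it is $S_d$. Let $B\subset\overline k$ be the set of finite branch points of $u$.

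Assume first that $e\ge1$. Choose $n$ with $e(p-1)\mid p^n-1$, and so large that
\[
f:=(p^n-1)/e
\]
exceeds both $p^{n/2}$ and $[k(B):k]$. Let $\omega$ be a primitive element of $\F_{p^n}$ and put $\zeta=\omega^e$. The {\it cyclotomic classes} of order $e$ are
\[
C_i=\omega^i\langle\zeta\rangle,\qquad 1\le i\le e.
\]
Since $p-1$ divides $f$, the integer $f$ is even, $\zeta^{f/2}=-1$, and each $C_i$ is stable under $\F_p^\ast$. Since $f>p^{n/2}$, we have $\F_p(\zeta)=\F_{p^n}$.

Let $\sigma$ be the $q$-power map of $k_f$. By the normal basis theorem, $k_f$ contains the regular $\F_p$-representation of $\langle\sigma\rangle$, which is semisimple. Hence there is a subgroup $V\subset k_f$ which we may identify with $\F_{p^n}$, so that $\sigma$ acts as multiplication by $\zeta$. Every nonzero element of $V$ has degree $f$ over $k$. If $e=0$, we put $V=0$ and $f=1$. In both cases, define
\[
A(Y)=\prod_{v\in V}(Y-v)\in k[Y],\qquad t=A(u),\qquad F=k(t).
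\]
The polynomial $A$ is additive and separable. So the normal closure of $k(u)/F$ is $k_f(u)$, with Galois group $V\rtimes\langle\sigma\rangle$, and it is unramified at all finite places.

Let $L$ be the normal closure of $K/F$, and put $\Gamma=\Gal(L/F)$. The set $X$ is partitioned into blocks of size $d$, indexed by $V$ according to the image $u+v$ of $u$. As $d$ is odd, there is an orthogonal decomposition $\Z_2[X]=\Z_2[V]\oplus W_\ast$. Here $\Z_2[V]$ consists of the vectors constant on blocks, and $W_\ast$ of those with sum zero on each block.

For $a\in\F_{p^n}$, let $\psi_a(v)=\exp(2\pi\sqrt{-1}\,\Tr(av)/p)$, where $\Tr$ is the absolute trace. The Gauss periods $\sum_{a\in C_i}\psi_a(v)$ are rational integers, because $C_i$ is stable under $\F_p^\ast$. Hence the idempotents
\[
\frac1{p^n}\sum_{v\in V}\Big(\sum_{a\in C_i}\psi_a(v)\Big)[v],\qquad 1\le i\le e,
\]
are $2$-integral, self-adjoint and fixed by $\sigma$. They give an orthogonal decomposition into factors
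\begin{equation}\label{eq:dec}
\Z_2[X]=W_0\oplus W_1\oplus\cdots\oplus W_e\oplus W_\ast.
\end{equation}
The factor $W_0$ is trivial of rank one. For $1\le i\le e$, the factor $W_i$ affords the representation of $V\rtimes\langle\sigma\rangle$ induced from $\psi_a$, where $a\in C_i$. From now on, ``factor'' means one of the summands in \eqref{eq:dec}. Note that $W_i^\sigma$ has rank one for $0\le i\le e$.

Every factor $W$ is a summand of a permutation module, so $H^1(\langle\delta\rangle,W)=0$ for each $\delta\in\Gamma$. Therefore
\begin{equation}\label{eq:inv}
(W/2^lW)^\delta=W^\delta/2^lW^\delta\qquad(l\ge1).
\end{equation}

\begin{proposition}\label{prop:group}
The following hold.
\begin{itemize}
\item[(1)] There is a finite place $v_1$ of $F$ with $n_{v_1}=[K:F]-1$.
\item[(2)] The $\F_2[\Gamma]$-modules $W/2W$ are absolutely irreducible and pairwise non-isomorphic.
\item[(3)] There are $\gamma,\gamma'\in\Gamma$ such that $W_i^\gamma$ and $W_i^{\gamma'}$ have rank one for $0\le i\le e$, the module $W_\ast^\gamma$ has rank one, and $W_\ast^{\gamma'}=0$.
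\end{itemize}
\end{proposition}
\begin{proof}
(1) The fibre of $A$ over $A(b)$ is $b+V$. By the choice of $f$, it meets $B$ only in $b$. So the place $v_1$ below $A(b)$ has the required property.

(2) Inertia at $v_1$ acts on $X$ as a transposition inside one block. The stabilizer of a block acts on it as $S_d$, and $\Gamma$ is transitive on blocks. Hence $\Gamma$ contains the full product $S_d^V$.

Over $\overline\F_2$, the sum-zero representation of $S_d$ is irreducible, since $d$ is odd. Thus $W_\ast\otimes\overline\F_2$ is a sum of pairwise non-isomorphic irreducible $S_d^V$-modules permuted transitively by $\Gamma$. Likewise, for $i\ge1$, the module $W_i\otimes\overline\F_2$ is a sum of distinct characters of $V$ permuted transitively by $\sigma$. This proves absolute irreducibility. The group $S_d^V$ acts nontrivially only on $W_\ast/2W_\ast$, and the other modules are distinguished by $V$.

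(3) Since $S_d^V\subseteq\Gamma$, we can lift $\sigma$ to an element $\gamma'$ with exactly one cycle on $X$ above each cycle of $\sigma$ on $V$. We can also lift it to an element $\gamma$ with two cycles above $0\in V$ and one above every other cycle. The rank of the invariants in a permutation module is the number of cycles, so these elements have the stated properties.
\end{proof}

\subsection{A pure eigenvalue for each class}
A semi-primitive Gauss sum is pure because a power of Frobenius takes the character to its inverse. The same symmetry, in the form given to it by Ulmer~\cite{U07}, yields the following result. By the {\it finite conductor} of $E$ we mean the part of its conductor supported at the finite places.

\begin{proposition}\label{prop:forced}
Let $E/F$ be non-isotrivial and tamely ramified at $\infty$, with finite conductor of odd degree. Then $R_{W_i}$ is odd for $1\le i\le e$.
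\end{proposition}
\begin{proof}
We have $H_{W_i}\otimes\overline\Q_2=\bigoplus_{a\in C_i}H_a$, where $H_a$ is the part with coefficients $T_2E\otimes\psi_a$. The map $\phi$ permutes these $f$ spaces cyclically. Hence $R_{W_i}$ is the multiplicity of $1$ as a root of the characteristic polynomial of $\Phi=\phi^f$ on one space $H_a$.

The character $\psi_a$ is unramified at the finite places and wildly ramified at $\infty$. So the conductor exponent of $T_2E\otimes\psi_a$ at $\infty$ is twice that of $\psi_a$. By the Grothendieck--Ogg--Shafarevich formula, $\dim H_a$ is the degree of the conductor of $T_2E\otimes\psi_a$ minus $4$. It is therefore odd.

The dual of $H_a$ is $H_{-a}=\phi^{f/2}H_a$. So $[\xi,\eta]=\langle\xi,\phi^{f/2}\eta\rangle$ is a nondegenerate $\Phi$-invariant bilinear form on $H_a$, and
\[
[\eta,\xi]=\langle\phi^{f/2}\eta,\Phi\xi\rangle=[\Phi\xi,\eta].
\]
Taking determinants gives $\det\Phi=1$. The eigenvalues other than $\pm1$ occur in inverse pairs. Hence $-1$ has even multiplicity, and $1$ has odd multiplicity.
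\end{proof}

\subsection{The choice of the $j$-invariant}
For $0\le i\le e$, let $y_i$ generate $W_i^\sigma$, and put $c_i=(y_i,y_i)$. Then $c_i\ne0$, since the invariants of a finite group of isometries form a nondegenerate subspace. Fix an integer
\begin{equation}\label{eq:m}
m\ge 3+\max_i\ord_2(c_i).
\end{equation}
Choose finite places $w_1,w_2,v_2,v_3$ of $F$, distinct from each other and from $v_1$, such that $w_1$ and $w_2$ have degree one, $v_2$ is unramified in $L$, and $v_3$ has odd degree. This is possible as $q\ge3$. Let $P_x\in k[t]$ be the monic prime of a finite place $x$, and put
\[
j=\frac{Z}{P_{w_1}^{2^{m+1}}P_{w_2}^{2^m}P_{v_1}P_{v_2}P_{v_3}},
\]
where $Z$ is irreducible and its degree exceeds that of the denominator by one. Thus $j$ has a simple zero, and its poles other than $w_1,w_2$ are simple. One of these poles is $\infty$, so every curve with invariant $j$ is tamely ramified at $\infty$.

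We call $E/F$ {\it admissible} if $j(E)=j$ and the following hold:
\begin{itemize}
\item[(A1)] $E$ has split multiplicative reduction at $w_1$ and $w_2$;
\item[(A2)] the finite conductor of $E$ has odd degree;
\item[(A3)] $w(E/F)=(-1)^\epsilon$ and $w(E/K)=(-1)^r$.
\end{itemize}
By Lemma~\ref{lem:sign}, admissibility is preserved by twists which are trivial at all bad places. By Proposition~\ref{prop:forced}, an admissible curve satisfies
\begin{equation}\label{eq:parities}
R_{W_0}\equiv\epsilon,\qquad R_{W_i}\equiv1\quad(1\le i\le e),\qquad R_{W_\ast}\equiv0\pmod 2.
\end{equation}

\begin{proposition}\label{prop:adm}
Admissible curves exist. For any of them, the field $\Omega=L(E[2])$ satisfies $\Gal(\Omega/F)=S_3\times\Gamma$, where $S_3=\mathrm{Aut}(E[2])$.
\end{proposition}
\begin{proof}
At a pole of $j$, some local quadratic twist is a Tate curve. So there is a curve with invariant $j$ which is split multiplicative at $w_1,w_2,v_1,v_2,v_3$. If (A2) fails, twist by a character which is ramified at $v_3$ and trivial at the other bad places. The conductor exponent at $v_3$ changes from $1$ to $2$, and all other exponents keep their parity. Thus we may assume (A1) and (A2).

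The degree $[K:F]$ is odd, so $n_{v_1}$ is even and $n_{v_2}$ is odd. Lemma~\ref{lem:sign}, with a suitable $\Sigma\subseteq\{v_1,v_2\}$, now gives (A3) as well.

A curve $y^2=x(x^2+\alpha x+\beta)$ has $j$-invariant $256(z+1)^3/z$, where $z=(\alpha^2-4\beta)/\beta$. All zeros of such a function have order divisible by $3$. Hence $E$ has no $F$-rational point of order $2$. Since $j$ has a simple pole at $v_2$, inertia there acts on $E[2]$ as a transposition, and so $G_F$ maps onto $S_3$. This inertia group acts trivially on $L$. Its conjugates therefore generate $S_3\times1$, which proves the last assertion.
\end{proof}

The field $\Omega$ and the modules $N_W$ do not change under quadratic twists. By Propositions~\ref{prop:group} and \ref{prop:adm}, the $N_W$ are absolutely irreducible and pairwise non-isomorphic. The normal subgroup of order $3$ in $S_3\times 1$ has no nonzero fixed vector in $N_W$. Consequently,
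\begin{equation}\label{eq:H01}
H^0(F,N_W)=0,\qquad H^1(\Gal(\Omega/F),N_W)=0.
\end{equation}

\section{An application of Selmer groups to the remaining zeros}

\subsection{A criterion for minimal vanishing}\label{subsec:crit}
Let $E$ be admissible and let $W=W_i$ with $0\le i\le e$. Let $w$ be $w_1$ or $w_2$, and put $l=m+1$ or $l=m$ accordingly. The factor $W$ is unramified at $w$. Frobenius at $w$ acts on $V$ by an affine map with linear part $\sigma$. This map has a fixed point, so it is conjugate to $\sigma$. Hence the Frobenius invariants of $W$ have a generator $y$ with $(y,y)=c_i$.

Tate's uniformization gives an exact sequence of $G_{F_w}$-modules
\[
0\to W(1)\to T_W\to W\to0.
\]
The connecting map from $H^0(I_w,W)=W$ to $H^1(I_w,W(1))=W$ is multiplication by $\pm2^l$, and $H^1(I_w,W)$ is torsion-free. So the torsion subgroup of $H^1(I_w,T_W)$ is $W/2^lW$, compatibly with Frobenius. By \eqref{eq:inv}, restriction to inertia defines a homomorphism
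\[
\beta_w\colon H^1(F_w,T_W)\to(\Z/2^l\Z)\,y\cong\Z/2^l\Z.
\]
It is surjective: the Kummer class of a uniformizer, tensored with $y$, maps to a generator. Thus $\beta_w$ modulo $2$ is a nonzero linear form on $\cL_w$.

We now fix the subspaces $\cL'_x$ of Subsection~\ref{subsec:selmer}. Let $w_\ast$ be a place which splits completely in $\Omega$. Then $\cL_{w_\ast}(E,W_\ast)\neq0$ by \eqref{eq:locdim}.
\begin{itemize}
\item For $W_0$, let $\cL'_{w_1}$ be the kernel of $\beta_{w_1}$ modulo $2$.
\item For $W_i$ with $1\le i\le e$, let $\cL'_w$ be the kernel of $\beta_w$ modulo $2$ for both $w=w_1$ and $w=w_2$.
\item For $W_\ast$, let $\cL'_{w_\ast}$ be any hyperplane of $\cL_{w_\ast}$.
\end{itemize}
In all other cases, put $\cL'_x=\cL_x$. Thus
\begin{equation}\label{eq:kappa}
\kappa_{W_0}=\kappa_{W_\ast}=1,\qquad\kappa_{W_i}=2\quad(1\le i\le e).
\end{equation}

\begin{proposition}\label{prop:crit}
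Let $E$ be admissible, and assume that $\Sel'_W=0$ for every factor $W$. Then $R_{W_0}=\epsilon$, $R_{W_i}=1$ for $1\le i\le e$, and $R_{W_\ast}=0$.
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:rank} and \eqref{eq:H01}, we have $\dim H_W^{\phi=1}\le\kappa_W$ for every $W$. For $W_\ast$ this dimension is even, by Lemma~\ref{lem:parity} and \eqref{eq:parities}. So it is zero, and $R_{W_\ast}=0$.

Let $W=W_i$ with $0\le i\le e$. We claim that $\langle\xi,\xi\rangle\ne0$ for every $\xi\in\Lambda_W\setminus2\Lambda_W$. The reduction of $\xi$ is a nonzero element of $\Sel_W$, so it is not in $\Sel'_W$. Choose $b_1,b_2\in\Z_2$ representing $\beta_{w_1}(\xi)$ and $\beta_{w_2}(\xi)$. Then at least one of $b_1,b_2$ is a unit. We compute the terms of Lemma~\ref{lem:link}.

First let $x\ne w_1,w_2$ be a point at which $W$ is unramified. The torsion subgroup of $H^1(I_x,T_2E)$ is the $2$-primary part of the geometric component group of $E$ at $x$ \cite[Section~11]{SGA}. The component group has order at most $4$ for additive reduction. It is trivial for multiplicative reduction, because the pole of $j$ at $x$ is simple. Hence $4\lambda_x(\xi_x)=0$. The factor $W$ is ramified only when $x=\infty$ and $i\ge1$. In that case wild inertia has no invariants in $T_W$, so $H^1(I_x,T_W)=0$.

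Next let $w=w_h$ with $h\in\{1,2\}$, and let $l$ and $y$ be as above. Let $\tau$ generate the maximal pro-$2$ quotient of $I_w$. Choose a basis $z_1,z_2$ of $T_2E$ with $\tau z_1=z_1$ and $\tau z_2=z_2+2^lz_1$. Up to a unit, $\xi_w$ is represented by $\tau\mapsto b_hz_1\otimes y$, and we may take $s_w=2^{-l}b_hz_2\otimes y$. Therefore $\lambda_w(\xi_w)$ is a unit times $b_h^2c_i/2^l$.

It follows that, for some units $u_1,u_2\in\Z_2^\ast$,
\[
\langle\xi,\xi\rangle\equiv\frac{c_i}{2^{m+1}}\big(u_1b_1^2+2u_2b_2^2\big)\pmod{\tfrac14\Z_2}.
\]
The expression in parentheses has valuation $0$ if $b_1$ is a unit, and valuation $1$ otherwise. By \eqref{eq:m}, the right-hand side has valuation at most $-3$. This proves the claim.

Thus $H_W^{\phi=1}$ has no nonzero isotropic vector. As it is orthogonal to $(\phi-1)H_W$, these two spaces meet trivially. Hence $R_W=\dim H_W^{\phi=1}\le\kappa_W$, and the assertion follows from \eqref{eq:parities} and \eqref{eq:kappa}.
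\end{proof}

\subsection{The choice of the twist}\label{subsec:twist}
The next three lemmas follow the method of \cite{MR,KMR}. Call a place {\it silent} if it is unramified in $\Omega$ and its Frobenius has the form $(g,\delta)\in S_3\times\Gamma$, where $g$ has order $3$ and the order of $\delta$ is a power of $2$. Some power of such an element is $(g,1)$. So, by \eqref{eq:locdim},
\begin{equation}\label{eq:silent}
H^1(F_x,N_W)=0\quad\mbox{for all silent $x$ and all $W$}.
\end{equation}

\begin{lemma}\label{lem:char}
Let $S$ be a finite set of places containing those ramified in $\Omega$. Let $v\notin S$ be a place with Frobenius in $1\times\Gamma$. Then there is a quadratic character $\chi$ which is trivial at the places of $S$, ramified at $v$, and otherwise ramified only at silent places.
\end{lemma}
\begin{proof}
Put $S'=S\cup\{v\}$. Let $\mathcal A$ be the finite group of classes in $F^\ast/F^{\ast2}$ with even valuation outside $S'$, and let $\Delta$ be the discriminant of $E$. We claim that each $\alpha\in\mathcal A\setminus\{1,\Delta\}$ is a nonsquare at some silent place outside $S'$. If $\sqrt\alpha\notin\Omega$, this follows from Chebotarev's theorem. Otherwise, the character of $S_3\times\Gamma$ defined by $\alpha$ is nontrivial on $\Gamma$. It is then nontrivial on an element of $\Gamma$ of $2$-power order, and Chebotarev's theorem applies again. Let $S''$ consist of one such place for each $\alpha$.

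Let $\A^\ast$ be the idele group of $F$, and consider the open subgroup
\[
\mathcal U=F^\ast\A^{\ast2}\prod_{x\notin S'\cup S''}\mathcal O_x^\ast.
\]
Suppose that an idele $z$ with component $1$ outside $S'$ lies in $\mathcal U$, and let $\alpha\in F^\ast$ be the first factor in such a product. Then $\alpha$ has even valuation outside $S'$ and is a square at the places of $S''$. So its class is $1$ or $\Delta$. Both are squares at $v$, and hence $z_v$ is a square.

Consequently, for a ramified quadratic character $\chi_v$ of $F_v^\ast$, the character $z\mapsto\chi_v(z_v)$ of $\prod_{x\in S'}F_x^\ast$ extends to the $\F_2$-vector space $\A^\ast/\mathcal U$. Class field theory gives $\chi$.
\end{proof}

\begin{lemma}\label{lem:cheb}
Let $\delta\in1\times\Gamma$. For each factor $W$, let $Y_W\subset H^1(F,N_W)$ be a finite subspace and let $\mu_W\colon Y_W\to N_W/(\delta-1)N_W$ be a linear map. Then there are infinitely many places $v$ with Frobenius $\delta$ at which, for all $W$ simultaneously, the classes in $Y_W$ are unramified and the localization map
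\[
Y_W\to H^1_\ur(F_v,N_W)=N_W/(\delta-1)N_W
\]
is $\mu_W$.
\end{lemma}
\begin{proof}
Evaluation of cocycles gives a $\Gal(\Omega/F)$-equivariant homomorphism
\[
G_\Omega\to\bigoplus_W\Hom(Y_W,N_W).
\]
The target is semisimple. If the map were not surjective, its image would be killed by a nonzero equivariant map to some $N_W$. The $N_W$ are absolutely irreducible and pairwise non-isomorphic, so this would be evaluation at a nonzero $c\in Y_W$. Then $c$ would vanish on $G_\Omega$, contrary to \eqref{eq:H01}.

Lift $\delta$ to $\widetilde\delta\in G_F$. For $\tau\in G_\Omega$, we have $c(\tau\widetilde\delta)=c(\tau)+c(\widetilde\delta)$. By surjectivity, we can choose $\tau$ so that $c(\tau\widetilde\delta)$ represents $\mu_W(c)$ for all $W$ and all $c\in Y_W$. Now apply Chebotarev's theorem to $\tau\widetilde\delta$.
\end{proof}

If $\chi$ is trivial at $w_1,w_2,w_\ast$, then $E$ and $E^\chi$ are isomorphic at these places, and we use the same subspaces $\cL'_x$ there for both curves.

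\begin{lemma}\label{lem:step}
Let $E$ be admissible. Let $S$ contain $w_\ast$, the bad places of $E$ and the places ramified in $\Omega$, and let $v$ and $\chi$ be as in Lemma~\ref{lem:char}. Then $E^\chi$ is admissible. If $\Sel''_W(E)\to H^1_\ur(F_v,N_W)$ is surjective, then
\[
\Sel'_W(E^\chi)=\ker\big(\Sel'_W(E)\to H^1(F_v,N_W)\big).
\]
\end{lemma}
\begin{proof}
Admissibility follows from Lemma~\ref{lem:sign}. By \eqref{eq:silent} and Lemma~\ref{lem:transverse}, the conditions $\cL'_x$ for $E$ and $E^\chi$ agree at every $x\ne v$. So the right-hand side is contained in the left-hand side.

Conversely, let $c\in\Sel'_W(E^\chi)$. For any $c''\in\Sel''_W(E)$, the local Tate pairings of $c$ and $c''$ sum to zero, and they vanish at all $x\ne v$. By surjectivity, the localization $c_v$ is orthogonal to $H^1_\ur(F_v,N_W)$, and hence is unramified. Lemma~\ref{lem:transverse} gives $c_v=0$.
\end{proof}

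\begin{proposition}\label{prop:kill}
There is an admissible curve with $\Sel'_W=0$ for every factor $W$.
\end{proposition}
\begin{proof}
Fix an admissible curve, and consider its admissible twists by characters trivial at $w_1,w_2,w_\ast$. Write $s_W=\dim\Sel'_W$. Among these twists, choose $E$ for which the pair
\begin{equation}\label{eq:pair}
\Big(\sum_{W\ne W_0}s_W,\ s_{W_0}\Big)
\end{equation}
is lexicographically least. Suppose that $s_{W'}>0$ for some factor $W'$, and take $W'\ne W_0$ if possible.

Put $\delta=(1,\gamma)$ if $s_{W_\ast}>0$, and $\delta=(1,\gamma')$ otherwise. By Proposition~\ref{prop:group}~(3) and \eqref{eq:inv}, the space $N_W/(\delta-1)N_W$ has dimension $2$, except that it is zero when $W=W_\ast$ and $s_{W_\ast}=0$. By \eqref{eq:GW} and \eqref{eq:kappa}, we have
\[
\dim\Sel''_W=s_W+\kappa_W\ge\dim N_W/(\delta-1)N_W
\]
for every $W\ne W_0$, and also for $W=W'$. For these factors, choose surjections
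\[
\mu_W\colon\Sel''_W\to N_W/(\delta-1)N_W
\]
such that $\mu_{W'}$ is nonzero on $\Sel'_{W'}$. If $W'\neq W_0$, choose $\mu_{W_0}$ arbitrarily.

Take $S$ as in Lemma~\ref{lem:step}, a place $v\notin S$ as in Lemma~\ref{lem:cheb}, and $\chi$ as in Lemma~\ref{lem:char}. By Lemma~\ref{lem:step}, passing to $E^\chi$ decreases $s_{W'}$ and does not increase $s_W$ for any $W\ne W_0$. This decreases the pair \eqref{eq:pair}, a contradiction.
\end{proof}

\begin{remark}
This is where the second place $w_2$ is needed. The places used above affect $W_1,\ldots,W_e$ all at once. Since $\kappa_{W_i}=2$, a group $\Sel'_{W_i}$ which is already zero can be kept zero while the others are reduced. The resulting bound $R_{W_i}\le2$ is enough because $R_{W_i}$ is odd.
\end{remark}

\subsection{Elliptic curves of prescribed rank}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $E$ be as in Proposition~\ref{prop:kill}. By Proposition~\ref{prop:crit} and \eqref{eq:dec},
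\[
\ord_{s=1}L(E/K,s)=\epsilon+e=r.
\]
So $\rank E(K)\le r$. It remains to find $r$ independent points. Consider the representation $M=E(k_f(u))\otimes\C$ of $V\rtimes\langle\sigma\rangle$. If $\epsilon=1$, then $M$ contains the trivial representation, by Theorem~\ref{thm:qiu}~(1).

Let $1\le i\le e$ and $a\in C_i$. Put $F'=k_{f/2}(t)$ and $F''=k_f(t)$, and view $\psi_a$ as a character of $\Gal(k_f(u)/F'')=V$. Since $\sigma^{f/2}$ acts on $V$ by $-1$, the corresponding Hecke character is trivial on the norms from $F''$ to $F'$. These have index $2$ in the idele class group of $F'$, and $\psi_a$ has odd order. So $\psi_a$ is trivial on the ideles of $F'$.

The place of $F'$ above $w_1$ has degree one, and hence is inert in $F''$. The curve $E$ is split multiplicative there, and $\psi_a$ is unramified there. Furthermore, $L(E/F'',\psi_a,s)=L(E,W_i,s)$ has a simple zero at $s=1$. By Theorem~\ref{thm:qiu}~(2), $M$ contains $\psi_a$ or $\psi_{-a}$. It therefore contains the irreducible representation induced from $\psi_a$.

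We have found $r$ pairwise non-isomorphic constituents of $M$, each with a line fixed by $\sigma$. Since $M^\sigma=E(k(u))\otimes\C$, we obtain $\rank E(K)\ge r$. The finiteness of the Tate--Shafarevich group follows from (iv). Finally, there are infinitely many choices for the pole $v_2$ of $j$, and they give infinitely many $j$-invariants.
\end{proof}

\begin{corollary}
Let $\mathcal K$ be an infinite finitely generated field of odd characteristic. Then every $r\ge0$ is the rank of $E(\mathcal K)$ for infinitely many elliptic curves $E$ over $\mathcal K$ with distinct $j$-invariants.
\end{corollary}
\begin{proof}
Let $z$ be a member of a separating transcendence basis of $\mathcal K$ over $\F_p$, and let $K$ be the algebraic closure of $\F_p(z)$ in $\mathcal K$. Then $\mathcal K$ is the function field of a geometrically integral variety $Y$ over the global field $K$. The Albanese variety of $Y_{\overline K}$, taken with respect to rational maps, has potentially good reduction above all but finitely many places of $K$.

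In the construction above, choose $v_2$ not lying below any of the exceptional places. Since $j$ has a pole at $v_2$, the curve $E$ is not a quotient of this Albanese variety. So every rational map from $Y$ to $E$ is constant, and $E(\mathcal K)=E(K)$.
\end{proof}

\section{Concluding remarks}
We close with two comments on Theorem~\ref{thm:main}.

First, our argument does not cover characteristic $2$. Quadratic twists control the $2$-Selmer group, and we have used throughout that $E[2]$ is an irreducible \'etale Galois module. This fails when $p=2$, and we leave that case open.

Second, our curves descend to the proper subfield $F$ of $K$, and their ranks are accounted for by root numbers of factors of the $L$-function. The theorem is therefore consistent with the possibility, discussed in \cite[Section~4]{Po}, that ranks are bounded among the curves which do not descend to a proper subfield. The proof depends on the fact that $K$ has subfields of arbitrarily large index, so it gives no information about number fields.

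\end{document}
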